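\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Failure of Eliasson's Theorem for Two-Frequency Schr\"odinger Operators in the Sub-exponential Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Eliasson's theorem, a small analytic quasi-periodic potential with Diophantine frequency vector has zero Lyapunov exponent on its spectrum, and the spectrum is purely absolutely continuous. For one frequency, quantitative Aubry duality carries the small coupling theory to all $\alpha$ with $\beta(\alpha)<\infty$. We show that for two frequencies even $\beta(\alpha)=0$ is not enough. There is a dense set of such $\alpha\in\T^2$ for which the potential $2\lambda(\cos2\pi x_1+\cos2\pi x_2)$ has positive Lyapunov exponent at the top of the spectrum for \emph{every} $\lambda\neq0$. Pure absolute continuity, almost reducibility, and localization of the dual operator on $\Z^2$ then fail at all couplings. The Brjuno series of $\alpha$ may diverge as slowly as one likes, and it cannot converge.
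\end{abstract}

\section{Introduction and the Main results}

This paper is about the operator $H_x=H_{v,\alpha,x}$ on $\ell^2(\Z)$ given by
\begin{equation}\label{op}
(H_xu)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n .
\end{equation}
The potential $v$ is real analytic on $\T^2=\R^2/\Z^2$, and $x\in\T^2$ is the phase. The frequency $\alpha$ belongs to the set $\cI$ of vectors with $k\cdot\alpha\notin\Z$ for all $k\in\Z^2\setminus\{0\}$. The basic example is the two-frequency almost Mathieu potential
\begin{equation}\label{amo}
v(x)=2\lambda\cos2\pi x_1+2\lambda\cos2\pi x_2 .
\end{equation}

Three arithmetic conditions enter the discussion. Write $|k|=|k_1|+|k_2|$ and $\|t\|=\operatorname{dist}(t,\Z)$, and set
\[
\Psi(K)=\max_{0<|k|\le K}\|k\cdot\alpha\|^{-1},\qquad
\beta(\alpha)=\limsup_{K\to\infty}\frac{\ln\Psi(K)}{K}.
\]
The vector $\alpha$ is \emph{Diophantine} if $\Psi$ grows at most polynomially. It is \emph{Brjuno} if
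\begin{equation}\label{brj}
\sum_{n\ge0}2^{-n}\ln\Psi(2^n)<\infty,
\end{equation}
and \emph{sub-exponential} if $\beta(\alpha)=0$, that is, if the terms of \eqref{brj} tend to zero. The same definitions apply to any number of frequencies.

We recall what is known for small potentials.

For Diophantine $\alpha$, Eliasson \cite{E} proved that the Schr\"odinger cocycle is almost reducible at all energies in the spectrum, that it is reducible for almost every rotation number, and that the spectrum is purely absolutely continuous. See \cite{Amo} for the discrete KAM scheme. Chulaevsky and Dinaburg \cite{CD} proved localization for the dual operator at almost every phase. These results hold for any number of frequencies, with a smallness condition that depends on $\alpha$.

For one frequency the Diophantine condition is not needed. The Lyapunov exponent of a small potential vanishes on the spectrum for every irrational $\alpha$; see \cite{BJ,AJ}. Avila and Jitomirskaya \cite{AJ} developed a quantitative form of Aubry duality. Avila \cite{A1} extended it to $\beta(\alpha)=0$, and Liu and Yuan \cite{LY} to $\beta(\alpha)<\infty$. Conjugacy to rotations and almost reducibility were established without arithmetic assumptions in \cite{AFK,HY,A2}. For the almost Mathieu operator, $\beta(\alpha)$ is exactly the threshold that the logarithm of the coupling must exceed for localization at almost every phase \cite{AYZ,JL}.

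For several frequencies the picture has been incomplete. The cohomological equation is solvable in the analytic class precisely when $\beta(\alpha)=0$, whereas the general KAM theorems ask for the Brjuno condition \cite{R,CM}. The gap between the necessary and the sufficient condition is discussed in \cite{BCL}. Some non-Brjuno vectors, Liouvillean in a single direction, are treated in \cite{XYZ,HWZ}.

On the negative side, Bourgain \cite{B1} showed that for a given small coupling there are frequencies with some point spectrum. Those frequencies depend on the coupling, and Eliasson's theorem applies to them once it is lowered. A Liouvillean two-frequency counterexample announced by Avila and Jitomirskaya is reported in \cite{XYZ}. To our knowledge, the following question has remained open: \emph{for a fixed vector with $\beta(\alpha)=0$, does Eliasson's theorem hold at sufficiently small coupling?}

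We show that the answer is no, and that the borderline is the convergence of \eqref{brj}.

Given a sequence $\eps=(\eps_j)_{j\ge1}$ of positive numbers, let $\cA(\eps)$ be the set of $\alpha\in\cI$ for which there are positive integers $q_1<q_2<\cdots$ with
\begin{equation}\label{class}
\|k\cdot\alpha\|\ge e^{-\eps_jq_j}|k|^{-21}\qquad\text{whenever } q_j\le|k|<q_{j+1}.
\end{equation}
Such vectors satisfy $\beta(\alpha)\le\limsup\eps_j$.

Let $\cP$ be the set of real analytic $v$ whose Fourier coefficients $\hat v_k$ are all nonnegative, and for which $\{k:\hat v_k>0\}$ generates $\Z^2$. It is invariant under multiplication by positive constants, and it contains \eqref{amo} for $\lambda>0$. Let $E_*=E_*(\alpha,v)$ be the maximum of the spectrum of \eqref{op}, and let $L_*(\alpha,v)$ be the Lyapunov exponent at $E_*$.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] If $\sum\eps_j=\infty$, there is a set of $\alpha\in\cA(\eps)$, dense in $\T^2$, such that
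\[
L_*(\alpha,v)>0\qquad\text{for every }v\in\cP .
\]
\item[(ii)] If $\sum\eps_j<\infty$, every $\alpha\in\cA(\eps)$ is Brjuno. For every Brjuno $\alpha$ and every real analytic $v$, one has $L_*(\alpha,\lambda v)=0$ when $|\lambda|$ is small.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
There is a dense set of $\alpha\in\T^2$ with $\beta(\alpha)=0$ such that the following hold for the potential \eqref{amo} and every $\lambda\ne0$.
\begin{enumerate}
\item[(a)] For every $x$, the operator $H_x$ has nonempty singular spectrum.
\item[(b)] There is $\rho_0>0$ such that, at every energy in the spectrum with rotation number in $[0,\rho_0)$, the Schr\"odinger cocycle is not almost reducible.
\item[(c)] For every $\theta$, the operator on $\ell^2(\Z^2)$ given by
\[
(\hat H_\theta\phi)_k=\lambda\sum_{|l-k|=1}\phi_l+2\cos2\pi(\theta+k\cdot\alpha)\,\phi_k
\]
has nonempty continuous spectrum.
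\end{enumerate}
\end{corollary}

\begin{remark}
Part (i) is the new result. Part (ii) is Kozlov's theorem on quasi-periodic ground states \cite{K} under the Brjuno condition. Its proof is a standard iteration, included to show that (i) is sharp. Sharpness is meant in the scale of classes $\cA(\eps)$: we do not claim that every non-Brjuno vector is a counterexample. The results concern a neighborhood of $E_*$, and they do not exclude absolutely continuous spectrum at other energies.
\end{remark}

\subsection{Quantitative Aubry duality and outline of the paper}

Our question is suggested by the one-frequency work of Liu and Yuan \cite{LY}, which builds on \cite{AJ}. They pass exponential estimates between the dual operator and the cocycle. The vanishing of the Lyapunov exponent supplies an a priori bound on transfer matrices. A resonance of length $q$ costs at most $e^{C\beta q}$, which is affordable when the dual decay rate exceeds $C\beta$.

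We also pass estimates between the two sides, to prove that such a cost is really paid, and that with two frequencies it is never recovered. Suppose that $L_*=0$. An a priori bound and duality force the dual Green function, just above $E_*$, to be large at all sites $k$ where $\|\theta+k\cdot\alpha\|$ is small. If $\|q\alpha_1\|\approx e^{-\eps q}$, such sites occur at spacing $q$ along the first axis, and they lower the decay rate by $c\eps$.

With one frequency the phase eventually drifts away and this effect ends. With two, an occasional step along the second axis resets the phase, so the loss persists at all distances. Successive losses therefore add up. When $\sum\eps_j=\infty$ the decay rate is exhausted, and one more resonance contradicts $L_*=0$. No cancellation can occur, because the Green functions of both the operator and its dual are positive above $E_*$.

Section 2 collects the tools. Section 3 contains the duality estimates, and Section 4 the a priori bound. The effect of one resonance is computed in Section 5. Section 6 completes the proofs.

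\section{Preliminaries}

\subsection{Cocycles, Lyapunov exponent, almost reducibility}

For analytic $A:\T^2\to\mathrm{SL}(2,\R)$, put $A_N(x)=A(x+(N-1)\alpha)\cdots A(x)$ and
\[
L_N=\frac1N\int_{\T^2}\ln\|A_N(x)\|\,dx,\qquad L(\alpha,A)=\lim_N L_N=\inf_N L_N .
\]
We call the cocycle \emph{almost reducible} if a sequence of its continuous conjugates $B(x+\alpha)^{-1}A(x)B(x)$ converges uniformly to a constant. This is weaker than the usual analytic notion. An almost reducible cocycle is uniformly hyperbolic if the constant is hyperbolic. Otherwise it has $L=0$, by upper semicontinuity.

We use three known results. The first is due to Bourgain for Schr\"odinger cocycles with a fixed potential, and to Powell in general.

\begin{lemma}[\cite{B2,P}]\label{cont}
Fix $h>0$, and give analytic cocycles the uniform norm on the strip $|\Im x_1|,|\Im x_2|<h$. Then $(\alpha,A)\mapsto L(\alpha,A)$ is jointly continuous at every point with $\alpha\in\cI$.
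\end{lemma}

\begin{lemma}[Avalanche principle for four matrices, \cite{GS}]\label{ap}
Let $M_1,\dots,M_4\in\mathrm{SL}(2,\R)$ have norms at least $\mu$, where $\mu$ exceeds an absolute constant. Assume $\|M_{j+1}\|\|M_j\|<\mu^{1/2}\|M_{j+1}M_j\|$ for $j=1,2,3$. Then
\[
\Big|\ln\|M_4M_3M_2M_1\|+\sum_{j=2}^3\ln\|M_j\|-\sum_{j=1}^3\ln\|M_{j+1}M_j\|\Big|\le1 .
\]
\end{lemma}

\begin{lemma}[{\cite[Chapter 4]{B3}}]\label{fourier}
If $u$ is $1$-periodic and subharmonic on $|\Im z|<h$, and $|u|\le B$ there, then its restriction to $\R/\Z$ satisfies $|\hat u_k|\le C(h)B/|k|$ for $k\neq0$.
\end{lemma}

\subsection{Schr\"odinger cocycles and the dual model}

The Schr\"odinger cocycle is $A(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}$, and we write $L(E)$ for its Lyapunov exponent. The dual model acts on $\ell^2(\Z^2)$ by
\[
(\hat H_\theta\phi)_k=\sum_l\hat v_{k-l}\phi_l+2\cos2\pi(\theta+k\cdot\alpha)\,\phi_k .
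\]
For $\alpha\in\cI$, all $H_x$ and all $\hat H_\theta$ have the same spectrum $\Sigma$, by Aubry duality and minimality. It is the set of energies at which the cocycle is not uniformly hyperbolic. Its maximum $E_*$ is continuous in $(\alpha,v)$. See \cite{AS,D} for these standard facts.

\begin{lemma}\label{bloch}
If $E$ is an eigenvalue of some $\hat H_\theta$, then $L(E)=0$.
\end{lemma}

\begin{proof}
Let $u\in L^2(\T^2)$ have the eigenvector as its sequence of Fourier coefficients. The vector $U(x)=(e^{2\pi i\theta}u(x),u(x-\alpha))^T$ satisfies $A(x)U(x)=e^{2\pi i\theta}U(x+\alpha)$. By ergodicity $U\ne0$ almost everywhere. By recurrence, $\|A_N(x)U(x)\|=\|U(x+N\alpha)\|$ neither grows nor decays exponentially for almost every $x$. Oseledets' theorem gives $L(E)=0$.
\end{proof}

Put $|f|_h=\sum_k|\hat f_k|e^{h|k|}$. For an integer $r\ge1$, let $\cP_r$ consist of the $v\in\cP$ such that $|v|_{1/r}\le r$ and $\{k:|k|\le r,\ \hat v_k\ge1/r\}$ generates $\Z^2$. These sets exhaust $\cP$, and $\cP_r$ is compact in the norm $|\cdot|_{1/(2r)}$. By Lemma \ref{cont}, $L_*$ is continuous on $\cI\times\cP_r$.

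From here to the end of Section 5, $r$ is fixed and $v\in\cP_r$. The positive constants $C$ and $c$ depend only on $r$.

\subsection{Green functions and the integrated density of states}

For $E=E_*+\delta$ with $0<\delta\le1$, write
\[
G_x=(E-H_x)^{-1},\qquad \hat G_\theta=(E-\hat H_\theta)^{-1}.
\]
Let $T$ be $H_x$, $\hat H_\theta$, or the restriction of one of them to a set of sites. For large $C$, the operator $T+C$ has nonnegative entries and norm at most $E_*+C$, so
\begin{equation}\label{neumann}
(E-T)^{-1}=\sum_{j\ge0}\frac{(T+C)^j}{(E+C)^{j+1}} .
\end{equation}
Hence the entries of these resolvents are nonnegative, nonincreasing in $E$, and nondecreasing in the set of sites. All entries of $G_x$ and $\hat G_\theta$ are strictly positive. Moreover,
\begin{equation}\label{diag}
c\le\hat G_\theta(k,k)\le\|\hat G_\theta\|=\delta^{-1},\qquad
\hat G_\theta(k,l)=\hat G_{\theta+k\cdot\alpha}(0,l-k).
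\end{equation}

The integrated density of states $\cN$ is continuous, and $d\cN$ has support $\Sigma$. The rotation number is $(1-\cN)/2$. The Thouless formula \cite{AS} gives, for $E>E_*$,
\begin{equation}\label{thouless}
L(E)=\int\ln(E-E')\,d\cN(E'),\qquad L'(E)=\int_{\T^2}G_x(0,0)\,dx .
\end{equation}

\subsection{Resonant frequencies}

The next lemma adds a pair of resonances to a given frequency.

\begin{lemma}\label{freq}
Let $\alpha\in\T^2$ and $\eps>0$. Let $q<q'<2q$ be primes, with $q$ large in terms of $\eps$, and let $M\in\{1,q\}$. There are $\gamma\in[e^{-\eps q},2e^{-\eps q}]$ and $\alpha'\in\cI$, within $2/q$ of $\alpha$ in each coordinate, such that
\begin{align}
&q\alpha_1'\equiv\gamma,\qquad q'\alpha_2'\equiv-\sqrt2M\gamma\pmod 1,\label{res}\\
&\|k\cdot\alpha'\|\ge\gamma|k|^{-8}\qquad\text{for all }k\ne0,\label{dc}\\
&\|k\cdot\alpha'\|\ge(4q^2)^{-1}\qquad\text{for }0<|k|<q.\label{low}
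\end{align}
\end{lemma}

\begin{proof}
Choose reduced fractions $p/q$ and $p'/q'$ within $1/q$ of $\alpha_1$ and $\alpha_2$. Put $\alpha'=\big((p+\gamma)/q,\ (p'-\sqrt2M\gamma)/q'\big)$. Then \eqref{res} holds, and
\[
k\cdot\alpha'=\frac{k_1p}{q}+\frac{k_2p'}{q'}+\gamma s_k,\qquad s_k=\frac{k_1}{q}-\frac{\sqrt2Mk_2}{q'} .
\]
Since $|a^2-2b^2|\ge1$ for integers $(a,b)\ne(0,0)$, we have $(4q^4|k|)^{-1}\le|s_k|\le2|k|$ for $k\neq0$.

Let $0<|k|\le e^{\eps q/2}$, so that $|\gamma s_k|\le4e^{-\eps q/2}$. If $k\notin q\Z\times q'\Z$, then $\|k\cdot\alpha'\|\ge(qq')^{-1}-|\gamma s_k|\ge(4q^2)^{-1}\ge\gamma$. Otherwise $|k|\ge q$ and $\|k\cdot\alpha'\|=\gamma|s_k|\ge\gamma|k|^{-8}$.

For $|k|>e^{\eps q/2}$ we have $|s_k|\ge|k|^{-2}$. The set of $\gamma\in[0,1]$ with $\|k\cdot\alpha'\|<|k|^{-8}$ therefore has measure at most $C|k|^{-6}$. The union of these sets has measure at most $Ce^{-2\eps q}<e^{-\eps q}$. Choose $\gamma$ outside it.
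\end{proof}

\section{Estimates for the dual Green function}

Throughout this section $\alpha\in\cI$ and $E=E_*+\delta$. Define
\[
g(\delta)=\hat G_0(0,0).
\]
By the spectral theorem, $\delta g(\delta)$ is nondecreasing in $\delta$. The following lemma is the quantitative duality that we need.

\begin{lemma}\label{dual}
For $0<\delta\le c$:
\begin{enumerate}
\item[(a)] $L'(E_*+\delta)\le g(\delta)$;
\item[(b)] $L(E_*+\delta)\ge c\,g(\delta)^{-1/2}$;
\item[(c)] $g(\delta)/2\le\hat G_\theta(k,k)\le g(\delta)$ whenever $\|\theta+k\cdot\alpha\|\le\delta^{5/9}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with the Combes--Thomas argument. For $|\kappa|\le\sqrt\delta/2$, the real part of $e^{\kappa n}(E-H_x)e^{-\kappa n}$ is at least $\delta-2(\cosh\kappa-1)\ge\delta/2$. Hence
\begin{equation}\label{ct}
0<G_x(0,n)\le2\delta^{-1}e^{-\sqrt\delta|n|/2}.
\end{equation}
The function $u(x)=\sum_nG_x(0,n)e^{2\pi in\theta}$ satisfies
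\[
(E-v(x))u(x)-e^{2\pi i\theta}u(x+\alpha)-e^{-2\pi i\theta}u(x-\alpha)=1 .
\]
Taking Fourier coefficients gives $\hat u_k=\hat G_\theta(k,0)$. In particular,
\begin{equation}\label{identity}
\hat G_\theta(0,0)=\sum_na_ne^{2\pi in\theta},\qquad a_n=\int_{\T^2}G_x(0,n)\,dx>0 .
\end{equation}
Thus $g(\delta)=\sum a_n$. This proves (a), by \eqref{thouless}, and the upper bound in (c), by \eqref{diag}.

For $\|\theta\|\le\delta^{5/9}$, split the sum at $|n|=\delta^{-0.52}$ and use \eqref{ct}:
\[
g(\delta)-\hat G_\theta(0,0)\le2\pi\delta^{5/9-0.52}g(\delta)+C\delta^{-3/2}\exp(-\delta^{-0.02}/2).
\]
Since $g(\delta)\ge c$, the lower bound in (c) follows.

For (b), let $\psi^\pm$ be the positive solutions of $H_x\psi=E\psi$ that decay at $\pm\infty$. They satisfy $\int\ln(\psi_1^\pm/\psi_0^\pm)\,dx=\mp L$, where $L=L(E)$. For $n\ge0$,
\[
G_x(0,n)=\frac{\psi^-_0\psi^+_n}{\psi_0^+\psi_1^--\psi_1^+\psi_0^-},
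\qquad\text{so}\qquad
1+\frac1{G_x(0,1)}=\frac{\psi_0^+\psi_1^-}{\psi_1^+\psi_0^-}.
\]
Therefore $\int\ln(1+1/G_x(0,1))\,dx=2L$. The function $s\mapsto\ln(1+e^{-s})$ is convex, so Jensen's inequality gives $\exp\int\ln G_x(0,1)\,dx\ge(e^{2L}-1)^{-1}$. A second use of Jensen's inequality gives, for $n\ge1$,
\[
a_n\ge\exp\int\ln G_x(0,n)\,dx\ge\frac{e^{-(n-1)L}}{e^{2L}-1}.
\]
Summing over $n$ and using $L\le C$, we obtain $g(\delta)\ge cL^{-2}$.
\end{proof}

To measure decay on the dual side, define
\begin{equation}\label{dt}
e^{-d(k,l)}=\frac{\hat G_\theta(k,l)}{\sqrt{\hat G_\theta(k,k)\hat G_\theta(l,l)}},\qquad
\frac1{t(k,l)}=2\sqrt{\hat G_\theta(k,k)\hat G_\theta(l,l)}\,\sinh d(k,l),
\end{equation}
the second for $k\ne l$. Since $\hat G_\theta$ is positive definite, $d(k,l)>0$ for $k\ne l$. We add the subscripts $\delta,\theta$ when needed. The quantity $t$ plays the role of an effective conductance, and the next lemma is familiar from the theory of electrical networks.

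\begin{lemma}\label{metric}
The function $d$ satisfies the triangle inequality, and $d(k,l)\le C|k-l|$. The function $t_{\delta,\theta}(k,l)$ is nonincreasing in $\delta$.
\end{lemma}

\begin{proof}
For $k,n\ne l$, the number $\hat G_\theta(k,n)-\hat G_\theta(k,l)\hat G_\theta(l,n)/\hat G_\theta(l,l)$ is an entry of the Green function on $\Z^2\setminus\{l\}$. It is nonnegative by \eqref{neumann}. This is the triangle inequality.

Consider the $2\times2$ block of $\hat G_\theta$ on $\{k,l\}$. By \eqref{dt}, its inverse has off-diagonal entry $-t(k,l)$. The Schur complement formula therefore gives
\[
t(k,l)=\hat v_{k-l}+\sum_{k',l'\notin\{k,l\}}\hat v_{k-k'}\,\hat G'(k',l')\,\hat v_{l'-l},
\]
where $\hat G'$ is the Green function on $\Z^2\setminus\{k,l\}$. By \eqref{neumann}, this is nonincreasing in $\delta$ and at least $\hat v_{k-l}$.

If $\hat v_{k-l}\ge1/r$, then \eqref{diag} and \eqref{dt} give $d(k,l)\le C$. Each coordinate vector $e_i$ is a sum of at most $C$ such differences, so $d(k,l)\le C|k-l|$ in general.
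\end{proof}

\begin{definition}
For $i=1,2$, the \emph{dual decay rate} along $e_i$ is
\[
m_i(\alpha,v)=\inf_{0<\delta\le1}\ \inf_{n\ge1}\ \frac1n\max_\theta d_{\delta,\theta}(0,ne_i).
\]
For $\mu_1,\mu_2>0$, let $\cU_r(\mu_1,\mu_2)$ be the set of $\alpha\in\cI$ such that every $v\in\cP_r$ with $L_*(\alpha,v)=0$ satisfies $m_1(\alpha,v)<\mu_1$ and $m_2(\alpha,v)<\mu_2$. Let $\cU_r$ be the set of $\alpha\in\cI$ with $L_*(\alpha,v)>0$ for all $v\in\cP_r$.
\end{definition}

Lemma \ref{metric} gives $m_i\le C$. Hence $\cU_r(\mu,\mu)=\cI$ for some $\mu=\mu(r)$.

\begin{lemma}\label{open}
The sets $\cU_r$ and $\cU_r(\mu_1,\mu_2)$ are open in $\cI$. For each $\alpha\in\cU_r(\mu_1,\mu_2)$ there is $c_0>0$ with the following property. If $\alpha'\in\cI$ is close enough to $\alpha$, $v\in\cP_r$ and $L_*(\alpha',v)=0$, then at the frequency $\alpha'$
\begin{equation}\label{hop}
t_{\delta,\theta}(k,k+ne_i)\ge c_0e^{-\mu_in}
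\end{equation}
for all $\delta\le c_0$, all $\theta$ and $k$, all $n\ge1$, and $i=1,2$.
\end{lemma}

\begin{proof}
For fixed $\delta$, the operator $E_*+\delta-\hat H_\theta$ is strongly continuous in $(\theta,\alpha,v)$ and has uniformly bounded inverse. So $\max_\theta d_{\delta,\theta}(0,ne_i)$ is continuous on $\cI\times\cP_r$, and $m_i$ is upper semicontinuous. Openness follows from the continuity of $L_*$ and the compactness of $\cP_r$.

The set $Z=\{v\in\cP_r:L_*(\alpha,v)=0\}$ is compact. For $v\in Z$ and each $i$, there are $\delta_0,n_0$ such that $\max_\theta d_{\delta_0,\theta}(0,n_0e_i)<\mu_in_0$ on a neighborhood of $(\alpha,v)$. There, \eqref{diag} and Lemma \ref{metric} give $d_{\delta_0,\theta}(k,k+ne_i)\le\mu_in+Cn_0$. Consequently, for $\delta\le\delta_0$,
\[
t_{\delta,\theta}(k,k+ne_i)\ge t_{\delta_0,\theta}(k,k+ne_i)\ge\delta_0e^{-Cn_0}e^{-\mu_in}.
\]
Finitely many such neighborhoods cover $\{\alpha\}\times Z$. By continuity and compactness, they also contain every zero $(\alpha',v)$ of $L_*$ with $\alpha'$ close to $\alpha$.
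\end{proof}

\section{An a priori estimate at zero Lyapunov exponent}

In this section we assume that $0<\gamma<1$ and
\begin{equation}\label{dc2}
\|k\cdot\alpha\|\ge\gamma|k|^{-8}\qquad\text{for all }k\ne0 .
\end{equation}
The dependence of the estimates on $\gamma$ is essential. Fix $\sigma=1/2160$.

\begin{theorem}\label{large}
Let $(a,b)$ be $(3/2,\,1/4)$ or $(3,\,13/20)$. Suppose that \eqref{dc2} holds with $\gamma\le c$, and that $L_*(\alpha,v)=0$. Then there is $\delta\in[\gamma^a,\gamma^\sigma]$ with $g(\delta)\ge\delta^{-b}$.
\end{theorem}

We first bound the transfer matrices, by the method of Goldstein and Schlag \cite{GS}.

\begin{lemma}\label{rate}
If \eqref{dc2} holds and $L(E_*)=0$, then $L_N(E_*)\le C(N\gamma)^{-1/36}$ for every $N$ that is a power of two.
\end{lemma}

\begin{proof}
Put $s_N=(N\gamma)^{-1/36}$ and $u_N=N^{-1}\ln\|A_N\|$. Since $L_N\le C$, we may assume that $N\gamma$ is large.

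On a fixed complex strip, $u_N$ is subharmonic in each variable and $0\le u_N\le C$. Lemma \ref{fourier}, applied in each variable, gives $\sum_{|k|>K}|\hat u_N(k)|^2\le C/K$. Also $|u_N(x+\alpha)-u_N(x)|\le C/N$, so $\sum_k|\hat u_N(k)|^2\|k\cdot\alpha\|^2\le C/N^2$. With $K=(N\gamma)^{1/9}$ we get
\begin{equation}\label{var}
\int_{\T^2}|u_N-L_N|^2dx\le\frac CK+\frac{CK^{16}}{(N\gamma)^2}\le Cs_N^4 .
\end{equation}

Let $D_N=L_N-L_{2N}\ge0$, and suppose that
\begin{equation}\label{hyp}
L_N\ge s_N,\qquad D_N\le L_N/10 .
\end{equation}
By \eqref{var}, outside a set of measure $Cs_N^2$, the functions $u_N$ and $u_{2N}$ are within $L_N/100$ of their means at the points $x+jN\alpha$, $0\le j\le3$. For such $x$, the matrices $M_{j+1}=A_N(x+jN\alpha)$ have norms at least $\mu=e^{0.99NL_N}$, and
\[
\|M_{j+1}\|\|M_j\|\le e^{0.24NL_N}\|M_{j+1}M_j\| .
\]
Apply Lemma \ref{ap}, divide by $N$ and integrate. This gives $|4L_{4N}+2L_N-6L_{2N}|\le Cs_N^2$, and hence
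\begin{equation}\label{rec}
D_{2N}\le D_N/2+Cs_N^2 .
\end{equation}

Suppose now that $\ell:=L_N\ge2s_N$ and $D_N\le\ell/10$. Since $s_N$ is small, the errors in \eqref{rec} at the scales $2^jN$ sum to at most $\ell/1000$. By induction on $j\ge1$,
\[
D_{2^jN}\le0.051\,\ell,\qquad \sum_{i\le j}D_{2^iN}\le0.202\,\ell,
\]
and \eqref{hyp} holds at the scale $2^jN$. Then $L(E_*)\ge0.79\,\ell$, which is a contradiction.

It follows that $L_{2N}\le\max(0.9L_N,\,2s_N)$ whenever $N\gamma$ is large. Since $s_{2N}\ge0.9s_N$, induction over the powers of two finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Let $\kappa=1/60$, so that $\sigma=\kappa/36$. Both pairs satisfy $b<2/3$ and $a(1-b)\ge1+3\kappa$. Put
\[
\delta_0=\gamma^\sigma,\qquad\delta_1=\gamma^a,\qquad\delta_2=\gamma^{a-\kappa},
\]
and suppose that $g(\delta)<\delta^{-b}$ on $[\delta_1,\delta_0]$. Since $b/2<1-b$, Lemma \ref{dual}(a),(b) gives
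\begin{equation}\label{lower}
L(E_*+\delta_1)\ge c\delta_0^{b/2}-3\delta_0^{1-b}\ge\tfrac c2\,\delta_0^{b/2}.
\end{equation}

For an upper bound, choose a power of two $N\in[\gamma^{-1-\kappa},2\gamma^{-1-\kappa}]$. Let $H_x^N$ be the restriction of $H_x$ to $[0,N-1]$. Put $P_N(E,x)=\det(E-H^N_x)$, which is an entry of $A_N(x)$. For $E>E_*$, Fischer's inequality for positive definite matrices shows that $\int\ln P_N\,dx$ is subadditive in $N$. By \eqref{thouless},
\begin{equation}\label{fischer}
L(E)\le\frac1N\int_{\T^2}\ln P_N(E,x)\,dx .
\end{equation}

Let $X$ be the set of $x$ for which $H_x^N$ has an eigenvalue above $E_*-\delta_2$. By monotonicity in the set of sites, \eqref{thouless} and Lemma \ref{dual}(a),
\[
|X|\le2\delta_2\int\operatorname{tr}(E_*+\delta_2-H_x^N)^{-1}dx\le2N\delta_2\,g(\delta_2)\le2N\delta_2^{1-b}\le4\gamma^\kappa .
\]
On $X$ we use $\ln P_N(E_*+\delta_1,x)\le CN$. Off $X$,
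\[
P_N(E_*+\delta_1,x)\le(1+\delta_1/\delta_2)^NP_N(E_*,x)\le e^{N\gamma^\kappa}\|A_N(x)\|,
\]
where $A_N$ is taken at the energy $E_*$. Now \eqref{fischer} and Lemma \ref{rate} give
\[
L(E_*+\delta_1)\le L_N(E_*)+C\gamma^\kappa\le C\gamma^{\kappa/36}=C\delta_0 .
\]
For small $\gamma$ this contradicts \eqref{lower}.
\end{proof}

\section{The effect of one resonance}

Fix $\alpha\in\cU_r(\mu_1,\mu_2)$ and $\eps>0$. Let $\alpha'$ and $\gamma$ be given by Lemma \ref{freq}. All Green functions in this section are taken at the frequency $\alpha'$. The constant $C_0$ may depend on $r,\alpha,\mu_1,\mu_2$, but not on $q$ or $v$.

Both proofs use the same walk on $\Z^2$. Suppose that $\theta+k_0\cdot\alpha'\equiv s_0\in[0,\gamma)$. Define
\begin{equation}\label{walk}
(k_{j+1},s_{j+1})=
\begin{cases}
(k_j+qe_1,\ s_j+\gamma)&\text{if }s_j<\sqrt2M\gamma,\\
(k_j+q'e_2,\ s_j-\sqrt2M\gamma)&\text{otherwise}.
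\end{cases}
\end{equation}
The sites $k_j$ are distinct. By \eqref{res}, $\theta+k_j\cdot\alpha'\equiv s_j\in[0,(1+\sqrt2M)\gamma)$ for all $j$.

\begin{theorem}\label{loss}
Let $\eta>0$ and $M=q$. For all large $q$,
\[
\alpha'\in\cU_r(\mu_1'+\eta,\ \mu_2),\qquad\text{where }\mu_1'=\max(\mu_1-\sigma\eps/4,\,0).
\]
The same holds with the two coordinates interchanged.
\end{theorem}

\begin{proof}
By Lemma \ref{open}, $\alpha'\in\cU_r(\mu_1,\mu_2)$ for large $q$. It remains to estimate $m_1(\alpha',v)$ when $L_*(\alpha',v)=0$.

Theorem \ref{large} provides $\delta\in[\gamma^{3/2},\gamma^\sigma]$ with $g(\delta)\ge\gamma^{-\sigma/4}$. Since $\alpha'\in\cI$, there is $R=R(\alpha')$ such that for every $\theta$ the walk can be started at a site with $|k_0|\le R$. All its phases satisfy $s_j\le\gamma^{5/6}\le\delta^{5/9}$. Lemma \ref{dual}(c) gives
\[
\hat G_\theta(k_j,k_j)\ge\tfrac12\gamma^{-\sigma/4}\ge\tfrac14e^{\sigma\eps q/4}.
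\]
For a step along $e_1$, \eqref{dt} and \eqref{hop} yield $\sinh d(k_j,k_{j+1})\le C_0e^{(\mu_1-\sigma\eps/4)q}$. Therefore
\[
d(k_j,k_{j+1})\le\mu_1'q+C_0 .
\]

Stop the walk after $n$ steps along $e_1$, and let $n'$ be the number of steps taken along $e_2$. The phase is nonnegative, so $n'\le(n+1)/q$ and $n'q'\le2(n+1)$. The endpoint is $k_0+nqe_1+n'q'e_2$.

We use the bound $d(k,l)\le C|k-l|$ for the steps along $e_2$, for the passage from $0$ to $k_0$, and for the passage from the endpoint to $nqe_1$. This gives
\[
\max_\theta d_{\delta,\theta}(0,nqe_1)\le n(\mu_1'q+C_0)+C(n+R).
\]
Divide by $nq$ and let $n\to\infty$. We obtain $m_1(\alpha',v)\le\mu_1'+(C_0+C)/q$, which is less than $\mu_1'+\eta$ for large $q$.
\end{proof}

Once both rates are small compared with $\eps$, the next resonance makes the Lyapunov exponent positive.

\begin{theorem}\label{final}
Suppose that $\mu_1,\mu_2\le\sigma\eps/50$, and let $M=1$. Then $\alpha'\in\cU_r$ for all large $q$.
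\end{theorem}

\begin{proof}
Assume that $L_*(\alpha',v)=0$ for some $v\in\cP_r$. Theorem \ref{large} provides
\[
\delta\in[\gamma^3,\gamma^\sigma]\qquad\text{with}\qquad g:=g(\delta)\ge\delta^{-13/20}.
\]
We shall show that $\hat G_0$ has too many entries of size $g$ for its norm to be $\delta^{-1}$.

Take $\theta=0$ and $k_0=0$ in \eqref{walk}. By \eqref{hop}, for large $q$ and all $\delta'\le c_0$,
\begin{equation}\label{t0}
t_{\delta'}(k_j,k_{j+1})\ge c_0e^{-\sigma\eps q/25}\ge t_0:=\gamma^{\sigma/20}.
\end{equation}
Note that $t_0\ge\delta^{1/20}$ and $t_0\ge\gamma^{1/20}$.

Let $l_0,l_1,\dots$ be, in order, the sites $k_j$ with $s_j\le\delta^{5/9}$. The number $s_j/((1+\sqrt2)\gamma)$ is the fractional part of $j(\sqrt2-1)$, and $\sqrt2-1$ has bounded partial quotients. Hence consecutive $l_i$ are at most $S$ steps apart, where
\begin{equation}\label{S}
1\le S:=C\max(1,\gamma\delta^{-5/9})\le C\min(\gamma^{-2/3},\delta^{-2/9}).
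\end{equation}
We claim that
\begin{equation}\label{claim}
t_\delta(l_i,l_{i+1})\ge\frac{t_0}{4S}.
\end{equation}

Put $\delta_*=(3\gamma)^{9/5}$. If $\delta\ge\delta_*$, every $k_j$ is selected, and \eqref{claim} follows from \eqref{t0}.

Suppose that $\delta<\delta_*$. Since $\delta g(\delta)$ is nondecreasing,
\[
g_*:=g(\delta_*)\ge\delta^{7/20}/\delta_*\ge c\gamma^{-3/4}.
\]
At $\delta_*$, Lemma \ref{dual}(c) applies to every $k_j$. By \eqref{dt} and \eqref{t0}, $d_{\delta_*}(k_j,k_{j+1})\le(t_0g_*)^{-1}$. The triangle inequality and \eqref{S} give
\[
d_{\delta_*}(l_i,l_{i+1})\le\frac{S}{t_0g_*}\le C\gamma^{1/30}\le1 .
\]
Since $\sinh s\le2s$ on $[0,1]$, \eqref{dt} yields $t_{\delta_*}(l_i,l_{i+1})\ge t_0/(4S)$. By Lemma \ref{metric}, $t_\delta\ge t_{\delta_*}$, and \eqref{claim} is proved.

At $\delta$, Lemma \ref{dual}(c) applies to every $l_i$. So \eqref{claim} gives $d_\delta(l_i,l_{i+1})\le4S/(t_0g)$. Let $n=\lfloor t_0g/(4S)\rfloor$. For $0\le i,j\le n$ we have $d_\delta(l_i,l_j)\le1$, and hence $\hat G_0(l_i,l_j)\ge g/(2e)$. Testing $\hat G_0$ on the indicator function of $\{l_0,\dots,l_n\}$, we find
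\[
\delta^{-1}\ge\frac{(n+1)g}{2e}\ge\frac{t_0g^2}{8eS}\ge c\,\delta^{\frac1{20}-\frac{13}{10}+\frac29}=c\,\delta^{-37/36}.
\]
Since $\delta\le\gamma^\sigma$, this is impossible for large $q$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The divergent case}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Start from any $\alpha^{(0)}\in\cI$ and any closed disc $B_0$ centered at it. We construct $\alpha^{(j)}$ from $\alpha^{(j-1)}$ by Lemma \ref{freq}, possibly with the coordinates interchanged, using $\eps=\eps_j$ and a large prime $q=q_j\ge8$.

We also choose a closed disc $B_j\subset B_{j-1}$ centered at $\alpha^{(j)}$, of radius at most $1/j$, so small that
\begin{equation}\label{disc}
\|k\cdot\alpha\|\ge\tfrac12\|k\cdot\alpha^{(j)}\|\qquad\text{for }\alpha\in B_j,\ 0<|k|<q_j .
\end{equation}
The prime $q_{j+1}>q_j$ is always taken so large that $\alpha^{(j+1)}$ is interior to $B_j$ and $q_{j+1}^{1/10}\ge4e^{\eps_jq_j}$.

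The steps are grouped into finite blocks, one for each $r=1,2,\dots$ (nothing needs to be done if $\cP_r$ is empty). Suppose that block $r$ starts from $\alpha^{(j_0)}$. This frequency lies in $\cU_r(\mu,\mu)$ with $\mu=\mu(r)$. Since $\sum\eps_j=\infty$, there are $j_0<j_1<j_2$ with
\[
\frac\sigma4\sum_{j_0<j\le j_1}\eps_j>\mu,\qquad\frac\sigma4\sum_{j_1<j\le j_2}\eps_j>\mu .
\]
Put $\mu_*=\sigma\eps_{j_2+1}/50$.

At the steps $j_0<j\le j_1$, apply Theorem \ref{loss} to the first coordinate, with tolerances $\eta$ whose sum is less than $\mu_*$. This gives $\alpha^{(j_1)}\in\cU_r(\mu_*,\mu)$. At the steps $j_1<j\le j_2$, do the same with the second coordinate. This gives $\alpha^{(j_2)}\in\cU_r(\mu_*,\mu_*)$. Theorem \ref{final} then gives $\alpha^{(j_2+1)}\in\cU_r$.

By Lemma \ref{open}, we may choose $B_{j_2+1}$ with $B_{j_2+1}\cap\cI\subset\cU_r$. This completes block $r$.

Let $\alpha$ be the common point of the discs. By \eqref{disc}, $\alpha\in\cI$. Therefore $\alpha\in\cU_r$ for every $r$, which means that $L_*(\alpha,v)>0$ for all $v\in\cP$.

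It remains to verify \eqref{class}. Let $q_j\le|k|<q_{j+1}$. If $|k|\le q_{j+1}^{1/10}$, then \eqref{dc} for $\alpha^{(j)}$ gives
\[
\|k\cdot\alpha^{(j+1)}\|\ge e^{-\eps_jq_j}|k|^{-8}-\frac{2|k|}{q_{j+1}}\ge\tfrac12e^{-\eps_jq_j}|k|^{-8}.
\]
Otherwise \eqref{low} gives $\|k\cdot\alpha^{(j+1)}\|\ge\frac14|k|^{-20}$. In both cases \eqref{class} follows from \eqref{disc} and $|k|\ge8$. Since $B_0$ was arbitrary, the vectors obtained are dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\eps_j=1/j$, so that $\beta(\alpha)=0$. A shift of $x$ by $(1/2,1/2)$ reduces the problem to $\lambda>0$. By Theorem \ref{main}(i) and Lemma \ref{cont}, $L>0$ on an open interval $J$ containing $E_*$.

By the Ishii--Pastur theorem and the constancy in $x$ of the absolutely continuous spectrum \cite{LS}, no $H_x$ has absolutely continuous spectrum in $J$. Since $J$ meets $\Sigma$, this proves (a).

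For $E\in J\cap\Sigma$, the cocycle has $L>0$ and is not uniformly hyperbolic, so it is not almost reducible. Since $\cN(E)<1$ for $E<E_*$, every energy in $\Sigma$ with a small enough rotation number lies in $J$. This proves (b).

By Lemma \ref{bloch}, no $\hat H_\theta$ has an eigenvalue in $J$. This proves (c).
\end{proof}

\subsection{The convergent case}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
For $\alpha\in\cA(\eps)$ we have $\ln\Psi(K)\le C(\alpha)+21\ln K+\sum_{q_j\le K}\eps_jq_j$. So the series \eqref{brj} is at most $C(\alpha)+2\sum\eps_j$. This proves the first assertion.

Now let $\alpha$ be Brjuno, let $|v|_{h_0}<\infty$ with $h_0>0$, and put
\[
\cL u=u(\cdot+\alpha)+u(\cdot-\alpha)+\lambda vu .
\]
We construct a positive analytic eigenfunction of $\cL$, following the ideas of \cite{K,R}. All functions are real, $\langle\cdot\rangle$ denotes the mean, and $C$ is now an absolute constant. Recall that $|\cdot|_h$ is an algebra norm.

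\emph{One step.} Suppose that
\[
\cL u=(E+f)u,\qquad|u-1|_h\le\tfrac1{10},\qquad|f|_h\le\Psi^{-3},
\]
where $\Psi=\Psi(K)\ge K$ and $K$ is large. Let $D^\pm w=\pm(w(\cdot\pm\alpha)-w)$ and $p=u\,u(\cdot+\alpha)$. For $|w|_h\le1/2$, set
\[
\tilde u=u(1+w),\qquad \xi=\frac{\langle u^2f(1+w)\rangle}{\langle u^2(1+w)\rangle},\qquad F(w)=u^2(f-\xi)(1+w).
\]
Then $|\xi|\le\Psi^{-3}$ and $|F(w)|_h\le C\Psi^{-3}$. A direct computation gives
\begin{equation}\label{newton}
u\,(\cL-E-\xi)\tilde u=F(w)+D^-(pD^+w),
\end{equation}
and the right side has mean zero.

Let $\Pi$ be the projection onto the Fourier modes $0<|k|\le K$. On its range, $D^\pm$ have inverses of norm at most $\Psi$. Since $|p-1|_h\le1/2$, the operator $\Pi p\Pi$ has an inverse of norm at most $2$ there. Hence the map
\[
w\mapsto-(D^-\Pi p\Pi D^+)^{-1}\Pi F(w)
\]
sends the ball $|w|_h\le1/2$ of this finite-dimensional space continuously into the ball of radius $C/\Psi$. By Brouwer's theorem it has a fixed point $w$.

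For this $w$, the right side of \eqref{newton} has norm at most $C/\Psi$ and contains only modes $|k|>K$. Therefore $\cL\tilde u=(E+\xi+\tilde f)\tilde u$, where for $0<s<h$
\[
|\tilde u-u|_h\le C/K,\qquad|\tilde f|_{h-s}\le e^{-sK}.
\]

\emph{Iteration.} Take $K=2^n$ and $s=s_n=3\cdot2^{-n}\ln\Psi(2^{n+1})$ for $n\ge n_0$. Then $\tilde f$ satisfies the hypothesis of the next step. By \eqref{brj}, we can choose $n_0$ so large that $\sum_{n\ge n_0}s_n<h_0/2$ and $\sum_{n\ge n_0}C2^{-n}<1/10$.

If $|\lambda v|_{h_0}\le\Psi(2^{n_0})^{-3}$, the iteration starts from $u=1$, $E=2$, $f=\lambda v$. It converges to a solution of $\cL u=Eu$ with $|u-1|_{h_0/2}\le1/10$.

The Fourier coefficients of $u$ form an eigenvector of $\hat H_0$ for the potential $\lambda v$. So $E\in\Sigma$, and $L(E)=0$ by Lemma \ref{bloch}. The sequence $u(x+n\alpha)$ is a positive solution of $H_x\psi=E\psi$, so $H_x\le E$ by the Schur test. Hence $E=E_*$.
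\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{A1} A. Avila, The absolutely continuous spectrum of the almost Mathieu operator, arXiv:0810.2965.
\bibitem{A2} A. Avila, Almost reducibility and absolute continuity I, arXiv:1006.0704.
\bibitem{AFK} A. Avila, B. Fayad, R. Krikorian, A KAM scheme for $\mathrm{SL}(2,\R)$ cocycles with Liouvillean frequencies, Geom. Funct. Anal. 21 (2011).
\bibitem{AJ} A. Avila, S. Jitomirskaya, Almost localization and almost reducibility, J. Eur. Math. Soc. 12 (2010).
\bibitem{AYZ} A. Avila, J. You, Q. Zhou, Sharp phase transitions for the almost Mathieu operator, Duke Math. J. 166 (2017).
\bibitem{AS} J. Avron, B. Simon, Almost periodic Schr\"odinger operators II. The integrated density of states, Duke Math. J. 50 (1983).
\bibitem{BCL} A. Bounemoura, C. Chavaudret, S. Liang, Reducibility of ultra-differentiable quasi-periodic cocycles under an adapted arithmetic condition, Proc. Amer. Math. Soc. 149 (2021).
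\bibitem{B1} J. Bourgain, On the spectrum of lattice Schr\"odinger operators with deterministic potential II, J. Anal. Math. 88 (2002).
\bibitem{B2} J. Bourgain, Positivity and continuity of the Lyapounov exponent for shifts on $\T^d$ with arbitrary frequency vector and real analytic potential, J. Anal. Math. 96 (2005).
\bibitem{B3} J. Bourgain, Green's Function Estimates for Lattice Schr\"odinger Operators and Applications, Ann. of Math. Stud. 158, Princeton, 2005.
\bibitem{BJ} J. Bourgain, S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, J. Stat. Phys. 108 (2002).
\bibitem{CM} C. Chavaudret, S. Marmi, Reducibility of quasiperiodic cocycles under a Brjuno--R\"ussmann arithmetical condition, J. Mod. Dyn. 6 (2012).
\bibitem{CD} V. Chulaevsky, E. Dinaburg, Methods of KAM-theory for long-range quasi-periodic operators on $\Z^\nu$. Pure point spectrum, Comm. Math. Phys. 153 (1993).
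\bibitem{D} D. Damanik, Schr\"odinger operators with dynamically defined potentials, Ergodic Theory Dynam. Systems 37 (2017).
\bibitem{E} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, Comm. Math. Phys. 146 (1992).
\bibitem{GS} M. Goldstein, W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann. of Math. 154 (2001).
\bibitem{Amo} S. Hadj Amor, H\"older continuity of the rotation number for quasi-periodic co-cycles in $\mathrm{SL}(2,\R)$, Comm. Math. Phys. 287 (2009).
\bibitem{HWZ} X. Hou, J. Wang, Q. Zhou, Absolutely continuous spectrum of multifrequency quasiperiodic Schr\"odinger operator, J. Funct. Anal. 279 (2020).
\bibitem{HY} X. Hou, J. You, Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems, Invent. Math. 190 (2012).
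\bibitem{JL} S. Jitomirskaya, W. Liu, Universal hierarchical structure of quasiperiodic eigenfunctions, Ann. of Math. 187 (2018).
\bibitem{K} S. M. Kozlov, Ground states of quasiperiodic operators, Dokl. Akad. Nauk SSSR 271 (1983).
\bibitem{LS} Y. Last, B. Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators, Invent. Math. 135 (1999).
\bibitem{LY} W. Liu, X. Yuan, H\"older continuity of the spectral measures for one-dimensional Schr\"odinger operator in exponential regime, J. Math. Phys. 56 (2015).
\bibitem{P} M. Powell, Continuity of the Lyapunov exponent for analytic multi-frequency quasiperiodic cocycles, Int. Math. Res. Not. (2024).
\bibitem{R} H. R\"ussmann, On the one-dimensional Schr\"odinger equation with a quasi-periodic potential, Ann. New York Acad. Sci. 357 (1980).
\bibitem{XYZ} X. Xu, J. You, Q. Zhou, Quasi-periodic solutions of NLS with Liouvillean frequency, Anal. PDE 14 (2021).
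\end{thebibliography}

\end{document}
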